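\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cint}{\int_{\mathrm{cell}}}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\uTr}{\operatorname{\underline{Tr}}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Absence of Symmetry Breaking and the Thermodynamic Limit in Density Functional Theory with Dirac Exchange for Compressed Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

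\begin{document}
\maketitle

\begin{abstract}
We study the thermodynamic limit of crystals in Kohn--Sham theory with a local spin density exchange-correlation energy. This energy is not convex, so the electrons of a large cluster need not have the periodicity of the nuclei. We prove that they do, for the physical value of the Dirac constant, once the crystal is sufficiently compressed. The lattice is only required to satisfy a non-resonance condition, which holds for all cubic lattices and for almost every lattice. The ground state is then unique, paramagnetic and the same in every supercell. Along any Van Hove sequence of clusters, the energy per cell, the spin densities and the density matrices converge to those of the unit cell problem. The same conclusions hold at a fixed lattice constant when the exchange term is weak, for insulators and for metals with a regular Fermi surface.
\end{abstract}

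\section{Introduction}

In this paper, we ask whether the Kohn--Sham ground state of a large piece of a crystal can be computed in a single unit cell. Most density functional calculations for solids assume that it can. The assumption is delicate because the exchange energy is concave in the density, and so favors spin and charge density waves. We show that it is correct for compressed crystals, which are metals, and for crystals with weak exchange.

The thermodynamic limit has been identified for the Thomas--Fermi model \cite{LS}, the Thomas--Fermi--von Weizs\"acker model \cite{CLL98} and the reduced Hartree--Fock model \cite{CLL01,CDL,GL}. All of these are convex. For the Schr\"odinger and Hartree--Fock models the limit of the energy exists \cite{Fef,HLS}, but those results do not identify it with a cell problem. For Kohn--Sham theory, E and Lu \cite{ELu} construct solutions close to a periodic one under assumed stability conditions; see the survey \cite{GLO}. Ricaud \cite{Ric} proved that periodicity holds for a small Dirac constant, and fails for a large one, in the orbital-free Thomas--Fermi--Dirac--von Weizs\"acker model. Gontier, Lewin and Nazar \cite{GLN} proved that it fails for Kohn--Sham crystals with a large Dirac constant. As far as we know, the periodic Kohn--Sham model has not been derived as a thermodynamic limit for any crystal with a nonzero exchange term.

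Let $\cL\subset\RR^3$ be a lattice with dual lattice $\cL^*$, and let $\Gamma$ be a parallelepiped unit cell. The nuclei of one cell lie at interior points $y_1,\dots,y_M$ of $\Gamma$ and have integer charges $z_j\ge1$, with sum $Z$. A finite set $\Lambda\subset\cL$ defines a cluster occupying $\Omega=\Lambda+\Gamma$. A state of the cluster is a pair $\gamma=(\gamma_+,\gamma_-)$ of operators on $L^2(\RR^3)$ with $0\le\gamma_\pm\le1$ and $\Tr\gamma_++\Tr\gamma_-=Z|\Lambda|$. We write $\rho_\pm$ for the spin densities and $\rho=\rho_++\rho_-$. The energy is
\begin{equation}\label{eq:cluster}
\cE_\Lambda(\gamma)=T(\gamma)+\beta\,C_\Lambda(\rho)+\alpha\int F(\rho_+,\rho_-)\ud x .
\end{equation}
Here $T(\gamma)=T(\gamma_+)+T(\gamma_-)$ with $T(\gamma_\sigma)=\Tr(-\frac12\Delta\gamma_\sigma)$, and
\[
C_\Lambda(\rho)=\frac12D(\rho,\rho)-\sum_{\ell\in\Lambda}\sum_j\int\frac{z_j\rho(x)}{|x-y_j-\ell|}\ud x+U_\Lambda,\qquad
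D(f,f')=\iint\frac{f(x)f'(y)}{|x-y|}\ud x\ud y,
\]
where $U_\Lambda$ is the nuclear repulsion. We denote the infimum of \eqref{eq:cluster} by $E_\Lambda$. In atomic units $\beta=1$; other values will arise by scaling.

Dirac exchange corresponds to $F=-\rho_+^{4/3}-\rho_-^{4/3}$ and $\alpha=\frac32(\frac3{4\pi})^{1/3}\approx0.93$. To allow for a correlation energy, we take any symmetric $F\in C^1([0,\infty)^2)\cap C^2((0,\infty)^2)$ such that
\begin{equation}\label{eq:F}
F(0,0)=0,\qquad|\nabla F|\le A(\rho_++\rho_-)^{1/3},\qquad|\nabla^2F|\le A\bigl(\rho_+^{-2/3}+\rho_-^{-2/3}\bigr)
\end{equation}
for some constant $A$.

Next we define the periodic problems. For functions and operators invariant under $N\cL$, let $\cint$, $\uTr$ and $\underline T$ denote the integral, trace and kinetic energy of a supercell divided by $N^3$. Let $\cA_N$ be the set of $N\cL$-periodic pairs with $0\le\gamma_\pm\le1$, $\underline T(\gamma)<\infty$ and $\uTr\gamma_++\uTr\gamma_-=Z$. Let $G$ be the $\cL$-periodic Coulomb kernel of mean zero, and put $V_{\rm n}=\sum_jz_jG(\cdot-y_j)$. Then
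\begin{equation}\label{eq:per}
\cE_\per(\gamma)=\underline T(\gamma)+\beta\Bigl(\frac12D_\per(\rho,\rho)-\cint V_{\rm n}\rho+U_\per\Bigr)+\alpha\cint F(\rho_+,\rho_-).
\end{equation}
Here $D_\per(f,f)=\frac1{4\pi}\cint|\nabla\phi|^2$, where $\phi$ is periodic and $-\Delta\phi/4\pi$ equals $f$ minus its mean. The Madelung constant is
\[
U_\per=\frac12\sum_{i\ne j}z_iz_jG(y_i-y_j)+\frac12\sum_jz_j^2\lim_{x\to0}\bigl(G(x)-|x|^{-1}\bigr).
\]
The unit cell problem is $I_\per=\inf_{\cA_1}\cE_\per$.

\begin{prop}\label{prop:exist}
For all $\alpha,\beta\ge0$ the infimum $I_\per$ is attained. A minimizer $\gamma$ also minimizes $\gamma'\mapsto\sum_\sigma\uTr(H_\sigma\gamma'_\sigma)$ on $\cA_1$, where
\begin{equation}\label{eq:V}
H_\sigma=-\tfrac12\Delta+V_\sigma,\qquad V_\sigma=\beta(G*\rho-V_{\rm n})+\alpha\,\partial_\sigma F(\rho_+,\rho_-).
\end{equation}
If $\alpha=0<\beta$, all minimizers have the same total density.
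\end{prop}

This follows from the direct method, as in \cite{CLL01,CDL}. The kinetic energy controls $\sqrt{\rho_\sigma}$ in $H^1(\Gamma)$, so
\begin{equation}\label{eq:HO}
\|\rho\|_{L^2(\Gamma)}\le C\bigl(1+\underline T(\gamma)\bigr)^{3/4},
\end{equation}
and the densities of a minimizing sequence are precompact in $L^2(\Gamma)$. The other two assertions follow from the convexity of $\cA_1$ and the strict convexity of $D_\per$ on densities of mass $Z$.

A sequence $\Lambda_n$ is a \emph{Van Hove sequence} if, for each $h>0$, only $o(|\Lambda_n|)$ points of $\Lambda_n$ lie within distance $h$ of $\cL\setminus\Lambda_n$. The use of a single cell is justified if the following three properties hold.
\begin{enumerate}
\item[(a)] There is an $\cL$-periodic projector $P$ such that $(P,P)$ is the only minimizer of $\cE_\per$ on $\cA_N$, for every $N\ge1$.
\item[(b)] Along every Van Hove sequence, $E_{\Lambda_n}/|\Lambda_n|\to I_\per$. The limit is the same if $\gamma_\pm$ are required to be projectors.
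\item[(c)] Along every Van Hove sequence, if $\cE_{\Lambda_n}(\gamma^n)\le E_{\Lambda_n}+o(|\Lambda_n|)$, then for $\sigma=\pm$
\[
\int_{\RR^3}|\rho^n_\sigma-\one_{\Omega_n}\rho_P|\ud x+\iint_{\Omega_n\times\Omega_n}|\gamma^n_\sigma(x,y)-P(x,y)|^2\ud x\ud y=o(|\Lambda_n|).
\]
\end{enumerate}

Let $k_F=(3\pi^2Z/|\Gamma|)^{1/3}$ be the Fermi momentum of free electrons. We call the crystal \emph{non-resonant} if no sphere of radius $k_F$ has its center in the convex hull of the points of $\cL^*$ that lie on it. This condition is invariant under dilations.

\begin{theorem}\label{thm1}
Fix a non-resonant crystal, $\beta=1$ and any $\alpha\ge0$. There is $a_0>0$ such that \textup{(a)--(c)} hold for the crystal with lattice $a\cL$ and nuclei $ay_j$, whenever $0<a<a_0$.

Moreover, for every $Z$, the crystal is non-resonant whenever $\cL$ has a basis whose Gram matrix has algebraic entries, and also for almost every $\cL$.
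\end{theorem}

In particular, Theorem~\ref{thm1} applies with the physical Dirac constant to every arrangement of nuclei on a simple, face-centered or body-centered cubic lattice.

For the second result we need the band structure. For real $V\in L^2(\Gamma)$, let $\lambda_1(k)\le\lambda_2(k)\le\cdots$ be the eigenvalues of
\[
H_k(V)=\tfrac12(-i\nabla+k)^2+V
\]
on periodic functions in $L^2(\Gamma)$. We normalize $\ud k$ so that the Brillouin zone $\Gamma^*$ has measure one, and put $n(V,\mu)=\int_{\Gamma^*}\#\{j:\lambda_j(k)<\mu\}\ud k$.

Given $\beta_0\ge0$, let $V_0$ be the potential \eqref{eq:V} for $(\beta,\alpha)=(\beta_0,0)$. Thus $V_0$ is the reduced Hartree--Fock potential, and $V_0=0$ if $\beta_0=0$. We say that the Fermi level is \emph{regular at coupling $\beta_0$} if there is $\mu_0$ with $2n(V_0,\mu_0)=Z$ whose Fermi surface $\Sigma=\{k\in\RR^3:\mu_0\in\operatorname{spec}H_k(V_0)\}$ has two properties.
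\begin{enumerate}
\item[(R1)] For each $k\in\Sigma$ there is a unit vector $\nu$ such that $\nu\cdot(-i\nabla+k)$ is positive definite on $\ker(H_k(V_0)-\mu_0)$.
\item[(R2)] For each $q\notin\cL^*$, the set $\Sigma\cap(\Sigma-q)$ has zero two-dimensional Hausdorff measure.
\end{enumerate}
For a simple band, (R1) says that the Fermi velocity does not vanish, while (R2) excludes perfect nesting. For an insulator $\Sigma$ is empty, and both hold.

\begin{theorem}\label{thm2}
Let $\beta=1$, and suppose that the Fermi level is regular at coupling $1$. There is $\alpha_0>0$ such that \textup{(a)--(c)} hold for $0\le\alpha<\alpha_0$.
\end{theorem}

Our starting point is the treatment of the hydrogen molecule by Holst, Hu, Lu, Marzuola, Song and Weare \cite{HHLMSW}. They regard weak Dirac exchange as a perturbation of the convex model at $\alpha=0$, and show that uniqueness, and hence spin symmetry, survives the perturbation. They also use dilations to trade the geometry for the coupling constants. We follow both ideas.

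Their implicit function theorem is not suited to a crystal, where the threshold must be independent of the volume and where a metal has no spectral gap. We replace it by a Lieb--Thirring inequality relative to the Fermi sea. Such inequalities, and the method of Section~\ref{sec:LT}, are due to Frank, Lewin, Lieb and Seiringer \cite{FLLS}, who build on Rumin \cite{Rum} and also allow a background potential under spectral hypotheses. The new ingredient is Lemma~\ref{lem:response}. It bounds the linear response uniformly on an open set of periodic potentials, including those for which bands cross at the Fermi level. This is needed because the self-consistent potential is not explicit, and because free bands do cross there.

Property (a) is proved in Section~\ref{sec:small}, and properties (b) and (c) in Section~\ref{sec:limit}. Section~\ref{sec:discussion} describes what remains open.

\section{Proof of symmetry in the small $\alpha$ regime}\label{sec:small}

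\subsection{The convex models: Case $\alpha=0$}

Consider the crystal dilated by $a$, with parameters $(\beta,\alpha,F)=(1,\alpha,F)$. We rescale lengths by $a$ and multiply the energy by $a^2$. This gives the original crystal with parameters
\[
(a,\;a\alpha,\;F_a),\qquad F_a(r_+,r_-)=a^4F(a^{-3}r_+,a^{-3}r_-).
\]
The function $F_a$ satisfies \eqref{eq:F} with the same $A$. Theorems~\ref{thm1} and~\ref{thm2} therefore follow from the next two statements.

\begin{theorem}\label{thm3}
Suppose that the Fermi level is regular at coupling $\beta_0\ge0$. There is $\varepsilon>0$, depending only on the crystal, $\beta_0$ and $A$, such that \textup{(a)--(c)} hold whenever $\beta>0$, $|\beta-\beta_0|<\varepsilon$ and $0\le\alpha<\varepsilon$.
\end{theorem}

\begin{lem}\label{lem:free}
The Fermi level of a non-resonant crystal is regular at coupling $0$. Lattices with an algebraic Gram matrix are non-resonant, and so is almost every lattice.
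\end{lem}

\begin{proof}
Here $V_0=0$ and $\mu_0=k_F^2/2$, and $\Sigma$ is the union of the spheres of radius $k_F$ centered on $\cL^*$. Two such spheres with different centers meet in at most a circle, which gives (R2).

The kernel of $H_k(0)-\mu_0$ is spanned by the plane waves $e^{iK\cdot x}$ with $K\in\cL^*$ and $|k+K|=k_F$. On these, $-i\nabla+k$ is diagonal with eigenvalues $k+K$. By non-resonance, $0$ is not in the convex hull of these vectors. A separating plane gives (R1).

If the crystal is resonant, Carath\'eodory's theorem shows that $k_F$ is the circumradius of a simplex of dimension $1$, $2$ or $3$ with vertices in $\cL^*$. The squared circumradius is a rational function of the inner products of the edges, with rational coefficients and homogeneous of degree one. For an algebraic Gram matrix, $k_F^2/\pi^2$ would therefore be algebraic. But $k_F^6/\pi^4=9Z^2/|\Gamma|^2$ is algebraic and nonzero, so $\pi$ would be algebraic, which is false.

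Finally, each of the countably many simplices imposes one real analytic equation on the Gram matrix. This equation fails at rational matrices, so its solutions form a null set.
\end{proof}

\subsection{Analysis of the linear response near $\alpha=0$}

From now on $(V_0,\mu_0)$ is as in the definition of a regular Fermi level. For a nearby pair $(V,\mu)$ we write $\xi_j(k)=\lambda_j(k)-\mu$. The functions $\xi_j$ are $\cL^*$-periodic. They depend continuously on $(k,V,\mu)$, because multiplication by $V$ maps $H^2$ to $L^2$ with norm at most $C\|V\|_{L^2(\Gamma)}$.

\begin{lem}\label{lem:response}
There are a neighborhood $\cU$ of $(V_0,\mu_0)$ in $L^2(\Gamma)\times\RR$ and a constant $C$ such that, for all $(V,\mu)\in\cU$, all $i,j$, all $s>0$ and all $q\in\RR^3$,
\begin{gather}
\bigl|\{k\in\Gamma^*:|\xi_j(k)|\le s\}\bigr|\le Cs,\label{eq:dos}\\
\int_{\Gamma^*}\frac{\one\bigl(\xi_j(k)<0<\xi_i(k+q)\bigr)}{\xi_i(k+q)-\xi_j(k)}\ud k\le C.\label{eq:lindhard}
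\end{gather}
\end{lem}

\begin{proof}
We shrink $\cU$ finitely many times without comment.

\emph{Step 1: local structure.} Fix $k_0\in\Sigma$. Let $m$ be the multiplicity of $\mu_0$ at $k_0$, and take $\nu$ from (R1). For $(k,V)$ near $(k_0,V_0)$ in $\CC^3\times L^2(\Gamma)$, a small circle around $\mu_0$ defines a Riesz projection $\Pi(k,V)$ of rank $m$. It is holomorphic in $k$, and continuous in $(k,V)$ as an operator from $L^2$ to $H^2$ \cite{Kato}. For real $k$, we call the $m$ enclosed eigenvalues the \emph{group} at $k_0$. All other eigenvalues satisfy $|\xi_j|\ge c>0$.

By continuity, $\Pi\,\nu\cdot(-i\nabla+k)\,\Pi\ge c\,\Pi$ for real $k$ near $k_0$. Write $k=k_0+y+t\nu$ with $y\perp\nu$. For fixed $y$, the group splits into branches that are analytic in $t$. By the Hellmann--Feynman formula, their derivatives are at least $c$. Hence the ordered eigenvalues of the group also increase in $t$ at rate at least $c$.

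Choose first $r'$, and then $r$ and $\cU$, small enough. For $|y|<r$, each $\xi_j$ in the group then has exactly one zero $t_j(y)$ in $(-r',r')$. On the cylinder $\{|y|<r,\ |t|<r'\}$,
\begin{equation}\label{eq:mono}
\xi_j\text{ has the sign of }t-t_j(y),\qquad|\xi_j|\ge c\,|t-t_j(y)|.
\end{equation}
Cover $\Sigma$ modulo $\cL^*$ by finitely many such cylinders, each shrunk by a factor of two. Outside them, every $|\xi_j|$ is bounded below. Integrating \eqref{eq:mono} in $t$ gives \eqref{eq:dos}.

\emph{Step 2: small $q$.} There is $q_*>0$ such that, if $k$ is in a shrunk cylinder and $|q|\le q_*$, then $k+q$ is in the full cylinder. The integrand of \eqref{eq:lindhard} is bounded unless $k$ lies in a shrunk cylinder and both $i$ and $j$ belong to its group. In that case write $q=q_\perp+q_\parallel\nu$ and put $t'=t_i(y+q_\perp)-q_\parallel$.

By \eqref{eq:mono}, the integrand vanishes unless $t'<t<t_j(y)$. On that interval the denominator is at least
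\[
c(t-t')+c(t_j(y)-t)=c\,(t_j(y)-t').
\]
The integral over $t$ is thus at most $1/c$. By periodicity, \eqref{eq:lindhard} holds whenever $\operatorname{dist}(q,\cL^*)\le q_*$.

\emph{Step 3: the remaining $q$.} By compactness it suffices to fix $k_0\in\RR^3$ and $q_0\notin\cL^*$, and to bound the integral over a neighborhood of $k_0$, uniformly for $(V,\mu,q)$ near $(V_0,\mu_0,q_0)$. The denominator equals $|\xi_j(k)|+|\xi_i(k+q)|$. We may therefore assume that $k_0$ and $k_0+q_0$ both lie in $\Sigma$, and that $j$ and $i$ belong to the respective groups.

Use the coordinates $(y,t)$ at $k_0$. Let $d_1(y,t)$ be the determinant of $H_k(V)-\mu$ on the range of $\Pi(k,V)$. Let $d_2(y,t)$ be the corresponding determinant of $H_{k+q}(V)-\mu$ for the group at $k_0+q_0$. Both functions are holomorphic near $0\in\CC^3$ and depend continuously on $(V,\mu,q)$.

At the base point $(V_0,\mu_0,q_0)$, the function $d_1(0,\cdot)$ has a zero of order exactly $m$ at $t=0$, since each branch has nonzero slope. Decrease $r'$, $r$ and the parameter neighborhood, in this order. By Rouch\'e's theorem, $d_1(y,\cdot)$ then has exactly $m$ zeros $\tau_1(y),\dots,\tau_m(y)$ in the complex disc $|t|<r'$, for all complex $|y|<r$. For real $y$ these are the numbers $t_j(y)$ of Step 1. Define the resultant
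\[
S(y)=\prod_{l=1}^m d_2\bigl(y,\tau_l(y)\bigr).
\]
It is a polynomial in the power sums
\[
\sum_{l=1}^m d_2(y,\tau_l(y))^p=\frac1{2\pi i}\oint_{|t|=r'}d_2^{\,p}\,\frac{\partial_td_1}{d_1}\ud t,\qquad p=1,\dots,m.
\]
Hence $S$ is holomorphic in $y$, and it is continuous in $(V,\mu,q)$ together with its $y$-derivatives. It is real for real $y$.

At the base point, $S$ does not vanish identically. Otherwise every line $\{y=\text{const}\}$ with $|y|<r$ would meet $\Sigma\cap(\Sigma-q_0)$. That set would then project onto a disc, contrary to (R2). Since $S(0)=0$ at the base point, there are a real direction $\omega$ and an integer $p\ge1$ with $\partial_\omega^pS(0)\ne0$. By continuity, $|\partial_\omega^pS|\ge c$ on a real disc $|y|<r_1$, for all nearby parameters.

A real function on an interval whose $p$-th derivative is at least $c$ in modulus has sublevel sets $\{|\cdot|\le s\}$ of length at most $C_p(s/c)^{1/p}$; see for instance \cite{CCW}. Applying this on lines parallel to $\omega$, we obtain
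\[
\bigl|\{|y|<r_1:|S(y)|\le s\}\bigr|\le Cs^{1/p}.
\]
Now suppose that $|\xi_j(k)|+|\xi_i(k+q)|\le s$ with $|y|<r_1$. Then $|t-t_j(y)|\le Cs$ by \eqref{eq:mono}, and $|d_2(y,t)|\le Cs$. It follows that $|d_2(y,t_j(y))|\le Cs$, and so $|S(y)|\le Cs$. Such points $k$ therefore form a set of measure at most $Cs^{1+1/p}$. Summing over dyadic values of $s$ bounds the integral.
\end{proof}

\subsection{A Lieb--Thirring inequality relative to the Fermi sea}\label{sec:LT}

Put $\Phi(t)=\min(t^2,|t|^{5/3})$. This function increases with $|t|$ and satisfies $\Phi(t+t')\le C(\Phi(t)+\Phi(t'))$.

\begin{prop}\label{prop:LT}
After shrinking $\cU$, there is $c_1>0$ with the following property. Let $(V,\mu)\in\cU$, $H=-\frac12\Delta+V$ and $P=\one(H<\mu)$. Then $c_1\le\rho_P\le1/c_1$. Moreover, for every $N$ and every $N\cL$-periodic operator $0\le\gamma\le1$ with $\underline T(\gamma)<\infty$, the difference $Q=\gamma-P$ satisfies
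\begin{equation}\label{eq:LT}
\cK(\gamma):=\uTr(H-\mu)Q\;\ge\;c_1\cint\bigl(\Phi(\rho_Q)+\Phi(\rho_{Q^2})\bigr).
\end{equation}
In particular, $\cK(\gamma)=0$ only for $\gamma=P$.
\end{prop}

No constraint is placed on the trace of $\gamma$.

\begin{proof}
Let $u_{j,k}$ be orthonormal eigenfunctions of $H_k(V)$. Only boundedly many bands reach below $\mu+1$. Their eigenfunctions are uniformly bounded in $L^\infty$, by the embedding $H^2\subset L^\infty$. This gives the upper bound on $\rho_P$.

Since $n(V_0,\mu_0)>0$, the level $\mu_0$ is above the bottom $\lambda_1(0)$ of the spectrum for $V_0$. That eigenvalue is simple, with a continuous and strictly positive eigenfunction. By continuity in $(k,V)$, we have $\xi_1(k)<0$ and $|u_{1,k}|\ge c$ for $k$ in a fixed ball around $0$. This gives the lower bound.

With $P^\perp=1-P$, write
\[
Q=A_+-A_-+B+B^*,\qquad A_+=P^\perp\gamma P^\perp,\quad A_-=P(1-\gamma)P,\quad B=P^\perp\gamma P .
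\]
Then $0\le A_\pm\le1$ and $\cK(\gamma)=\uTr|H-\mu|(A_++A_-)$. From $\gamma^2\le\gamma$ we get
\begin{equation}\label{eq:blocks}
Q^2\le A_++A_-,\qquad BB^*\le A_+,\qquad B^*B\le A_-.
\end{equation}

\emph{Diagonal blocks.} Let $\Pi_s=\one(|H-\mu|\le s)$. We claim that
\[
\rho_{\Pi_s}\le C(s+s^{3/2})\qquad\text{pointwise}.
\]
For $s\le1$ this follows from \eqref{eq:dos} and the bound on the eigenfunctions. For $s\ge1$, take $E=E_0+s$, with $E_0$ so large that $\|V(-\frac12\Delta+E)^{-1}\|\le\frac12$. Then $\|(H+E)^{-1}\|_{L^2\to L^\infty}\le CE^{-1/4}$, and therefore $\rho_{\Pi_s}\le\|\Pi_s\|^2_{L^2\to L^\infty}\le CE^{3/2}$.

For $X=A_\pm$, the triangle inequality gives $\rho_X^{1/2}\le\rho_{\Pi_s^\perp X\Pi_s^\perp}^{1/2}+\rho_{\Pi_s}^{1/2}$. Hence
\begin{equation}\label{eq:diag}
\begin{aligned}
\uTr|H-\mu|X&=\int_0^\infty\cint\rho_{\Pi_s^\perp X\Pi_s^\perp}\ud s\\
&\ge\cint\int_0^\infty\Bigl(\rho_X^{1/2}-C(s+s^{3/2})^{1/2}\Bigr)_+^2\ud s\;\ge\;c\cint\Phi(\rho_X).
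\end{aligned}
\end{equation}
In the last step we kept only $s\le c\min(\rho_X,\rho_X^{2/3})$.

\emph{Off-diagonal block.} Decompose $B=\sum_qe^{iq\cdot x}B_q$, where $q$ runs over $N^3$ representatives of $N^{-1}\cL^*/\cL^*$ and each $B_q$ is $\cL$-periodic. The term $e^{iq\cdot x}B_q$ maps Bloch waves of momentum $k$ to Bloch waves of momentum $k+q$. Let $b_{ij}(k,q)$ be its matrix element between $u_{j,k}$ and $u_{i,k+q}$. For almost every $k$, this element vanishes unless $\xi_j(k)<0<\xi_i(k+q)$. We sum only over such pairs, and put $\Delta_{ij}=\xi_i(k+q)-\xi_j(k)$. By \eqref{eq:blocks},
\begin{equation}\label{eq:b}
\sum_q\int_{\Gamma^*}\sum_{i,j}\Delta_{ij}|b_{ij}|^2\ud k=\uTr|H-\mu|(BB^*+B^*B)\le\cK(\gamma).
\end{equation}
The density of $B$ is $\sum_qe^{iq\cdot x}r_q$, where
\[
r_q=\int_{\Gamma^*}\sum_{i,j}b_{ij}\,u_{i,k+q}\,\overline{u_{j,k}}\ud k,\qquad\cint|\rho_B|^2=\sum_q\|r_q\|^2_{L^2(\Gamma)}.
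\]
For $w\in L^2(\Gamma)$, the Cauchy--Schwarz inequality gives
\[
|\langle w,r_q\rangle|^2\le\Bigl(\int_{\Gamma^*}\sum_{i,j}\Delta_{ij}|b_{ij}|^2\ud k\Bigr)\Bigl(\int_{\Gamma^*}\sum_{i,j}\frac{|\langle wu_{j,k},u_{i,k+q}\rangle|^2}{\Delta_{ij}}\ud k\Bigr).
\]
In the last factor, the terms with $\xi_i(k+q)\ge1$ contribute at most $C\|w\|^2$, by Bessel's inequality. The other terms are bounded in number and have numerators at most $C\|w\|^2$, so \eqref{eq:lindhard} applies to them. Together with \eqref{eq:b}, this yields
\begin{equation}\label{eq:off}
\cint|\rho_B|^2\le C\,\cK(\gamma).
\end{equation}
Since $\rho_Q=\rho_{A_+}-\rho_{A_-}+2\operatorname{Re}\rho_B$ and $\rho_{Q^2}\le\rho_{A_+}+\rho_{A_-}$, the estimates \eqref{eq:diag} and \eqref{eq:off} prove \eqref{eq:LT}.
\end{proof}

\subsection{Uniqueness near $\alpha=0$}

We now prove property (a) in Theorem~\ref{thm3}. Let $\gamma^*$ be any minimizer on $\cA_1$, with total density $\rho^*$ and potentials $V_\pm$ given by \eqref{eq:V}. The limits in this subsection are taken as $(\beta,\alpha)\to(\beta_0,0)$. They are uniform over minimizers and over all $F$ satisfying \eqref{eq:F}.

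First we show that $V_\pm\to V_0$ in $L^2(\Gamma)$. By \eqref{eq:HO} and comparison with a fixed state, $\underline T(\gamma^*)$ and $\|\rho^*\|_{L^2(\Gamma)}$ stay bounded. Hence the exchange-correlation part of $V_\pm$ is $O(\alpha)$ in $L^2(\Gamma)$, and the electrostatic part is $O(\beta)$. This settles the case $\beta_0=0$.

If $\beta_0>0$, the same bounds show that $\gamma^*$ minimizes the functional with parameters $(\beta_0,0)$ up to $o(1)$. Let $\rho^0$ be the minimizing density of that convex functional. By first order optimality, the energy excess of $\gamma^*$ is at least $\frac{\beta_0}2D_\per(\rho^*-\rho^0,\rho^*-\rho^0)$. Thus $G*(\rho^*-\rho^0)\to0$ in $H^1(\Gamma)$, and again $V_\pm\to V_0$.

Next we find $\mu\to\mu_0$ such that
\begin{equation}\label{eq:mu}
n(V_+,\mu)+n(V_-,\mu)=Z.
\end{equation}
If $\Sigma$ is empty, we take $\mu=\mu_0$. Otherwise a band crosses $\mu_0$, by \eqref{eq:mono}. Then $n(V_0,\mu_0-s)<Z/2<n(V_0,\mu_0+s)$ for every $s>0$. The bands of $V_\pm$ converge uniformly in $k$ to those of $V_0$, and $n(V_\pm,\cdot)$ is continuous near $\mu_0$ by \eqref{eq:dos}. The intermediate value theorem gives $\mu$.

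For $\varepsilon$ small we thus have $(V_\pm,\mu)\in\cU$. Let $P_\sigma=\one(H_\sigma<\mu)$, and let $\cK_\sigma$ be the corresponding functional in \eqref{eq:LT}. By \eqref{eq:mu}, the pair $(P_+,P_-)$ lies in $\cA_1$. Proposition~\ref{prop:exist} then gives $\cK_+(\gamma^*_+)+\cK_-(\gamma^*_-)\le0$, so that $\gamma^*_\sigma=P_\sigma$.

Put $r=(\rho_{P_+},\rho_{P_-})$, which takes values in $[c_1,1/c_1]^2$. For $\delta=(\delta_+,\delta_-)$ with $r+\delta\in[0,\infty)^2$, let
\[
R(\delta)=F(r+\delta)-F(r)-\nabla F(r)\cdot\delta .
\]
By \eqref{eq:F}, $|R(\delta)|\le C|\delta|^2$ when $|\delta|\le c_1/2$, and $|R(\delta)|\le C|\delta|^{4/3}$ otherwise. After decreasing $\varepsilon$, we therefore have
\begin{equation}\label{eq:R}
\alpha|R(\delta)|\le\frac{c_1}2\bigl(\Phi(\delta_+)+\Phi(\delta_-)\bigr).
\end{equation}
Now let $\gamma\in\cA_N$ for any $N$, and set $\delta_\sigma=\rho_\sigma-\rho_{P_\sigma}$. Expanding \eqref{eq:per} and using \eqref{eq:LT} and \eqref{eq:R}, we find
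\begin{align*}
\cE_\per(\gamma)-I_\per
&=\sum_\sigma\cK_\sigma(\gamma_\sigma)+\frac\beta2D_\per(\rho-\rho^*,\rho-\rho^*)+\alpha\cint R(\delta)\\
&\ge\frac12\sum_\sigma\cK_\sigma(\gamma_\sigma).
\end{align*}
Hence $(P_+,P_-)$ is the only minimizer on $\cA_N$. Exchanging the spins preserves the energy, so $P_+=P_-=:P$. This proves (a).\qed

\begin{rem}
Only the positivity of the Hartree term entered the last inequality. Spin density waves, which that term does not see, are excluded by the one-body estimate \eqref{eq:LT}, exactly as charge density waves are.
\end{rem}

\section{The limit of large clusters}\label{sec:limit}

In this section, we prove properties (b) and (c) in Theorem~\ref{thm3}. The parameters $\beta>0$ and $\alpha$ are now fixed, and constants may depend on them. We drop the index of the Van Hove sequence. Since $P_+=P_-=P$, we have $\rho^*=2\rho_P$, and we write $V$ and $\cK$ without a spin index.

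\subsection{Screening and localization}

Around each nucleus choose a small ball, such that the balls are disjoint and each lies inside a cell. Place $z_j$ smooth, radial, orthonormal functions in the ball around each nucleus of charge $z_j$. Let $\gamma_0$ be one half of the projector onto all these functions, and let $\gamma_{0,\Lambda}$ be its part in $\Omega$.

The density $\rho_0=2\rho_{\gamma_0}$ neutralizes each nucleus radially. By Newton's theorem, the potential $W$ generated by $\rho_0$ and the nuclei is supported in the balls. It is periodic and belongs to $L^{5/2}(\Gamma)$. Let $c_0$ be the electrostatic energy of the $M$ isolated neutral atoms of one cell. Then
\begin{equation}\label{eq:CL}
C_\Lambda(\rho)=\frac12D(f,f)+\int_\Omega Wf+c_0|\Lambda|,\qquad f=\rho-\one_\Omega\rho_0 .
\end{equation}
Similarly, put $f^*=\rho^*-\rho_0$ and $\phi=G*f^*$. The bracket in \eqref{eq:per}, evaluated at $\rho^*$, equals
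\begin{equation}\label{eq:Cper}
C^*=\frac12\int_\Gamma\phi f^*+\int_\Gamma Wf^*+c_0,\qquad\text{where}\quad\int_\Gamma\phi f^*=\frac1{4\pi}\int_\Gamma|\nabla\phi|^2.
\end{equation}
Both formulas follow by smearing the nuclei radially, expanding the Coulomb energy, and subtracting the nuclear self-energies. Also, up to an additive constant,
\begin{equation}\label{eq:Vstar}
V=\beta(\phi+W)+\alpha v,\qquad v=\partial_+F(\rho_P,\rho_P)=\partial_-F(\rho_P,\rho_P).
\end{equation}
The functions $\phi$ and $v$ are bounded.

We need a cutoff that creates no surface charge. Let
\[
\theta=|\Gamma|^{-3}\,\one_\Gamma*\one_\Gamma*\one_\Gamma*\one_\Gamma .
\]
This function is nonnegative, $C^2$ and compactly supported, and its translates by $\cL$ sum to $1$. Its Fourier transform vanishes to fourth order on $\cL^*\setminus\{0\}$. Since $f^*$ is periodic with mean zero, Poisson summation shows that $\theta f^*$ has vanishing moments of order at most $3$.

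Let $\Lambda'$ be the set of $\ell\in\Lambda$ for which $\theta(\cdot-\ell)$ is supported in $\overline\Omega$, and define
\[
g=\sum_{\ell\in\Lambda'}\theta(\cdot-\ell),\qquad\chi=\sqrt g,\qquad\eta=\sqrt{1-g}.
\]
Both $g$ and $1-g$ are nonnegative with uniformly bounded second derivatives. Hence $\nabla\chi$ and $\nabla\eta$ are uniformly bounded. Let $\Omega'$ be the union of the cells on which $g=1$. By the Van Hove property, the layer $\Omega\setminus\Omega'$ consists of $o(|\Lambda|)$ cells, and $|\Lambda\setminus\Lambda'|=o(|\Lambda|)$.

\subsection{Upper bound}

For both spins take
\begin{equation}\label{eq:trial}
\gamma_\sigma=\chi P\chi+\eta\gamma_{0,\Lambda}\eta .
\end{equation}
Then $0\le\gamma_\sigma\le\chi^2+\eta^2=1$, and $f=gf^*$ has integral zero. So this is a state of the cluster. It agrees with $(P,P)$ on $\Omega'$, and each cell of the layer contributes a bounded amount to every term of the energy other than $D(f,f)$.

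For that term, write $f=\sum_{\ell\in\Lambda'}s_\ell$ with $s_\ell=\theta(\cdot-\ell)f^*$. The potential of $s_0$ is $O(|x|^{-5})$ at infinity. The potentials of all the $s_\ell$, $\ell\in\cL$, thus sum to a periodic solution of Poisson's equation, which is $\phi$ plus a constant. Consequently
\[
D(f,f)=|\Lambda|\sum_{\ell\in\cL}D(s_0,s_\ell)+o(|\Lambda|)=|\Lambda|\int_\Gamma\phi f^*+o(|\Lambda|).
\]
By \eqref{eq:CL} and \eqref{eq:Cper}, we conclude that
\begin{equation}\label{eq:upper}
E_\Lambda\le\cE_\Lambda(\gamma)=|\Lambda|I_\per+o(|\Lambda|).
\end{equation}

\subsection{Lower bound and convergence of the states}

Let $\gamma$ be any cluster state with $\cE_\Lambda(\gamma)\le C|\Lambda|$. The Lieb--Thirring inequality \cite{LT} gives $\int\rho^{5/3}\le CT(\gamma)$. By H\"older's inequality,
\[
\int_\Omega|W|\rho\le C|\Lambda|^{2/5}T(\gamma)^{3/5},\qquad\int|F(\rho_+,\rho_-)|\le C\int\rho^{4/3}\le C|\Lambda|^{1/2}T(\gamma)^{1/2}.
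\]
Inserting these bounds and \eqref{eq:CL} in \eqref{eq:cluster}, we obtain the a priori estimate
\begin{equation}\label{eq:apriori}
T(\gamma)+\int\rho^{5/3}+D(f,f)\le C|\Lambda|.
\end{equation}

Few electrons lie outside $\Omega'$. Indeed,
\begin{equation}\label{eq:gf}
\Bigl|\int gf\Bigr|\le C\|\nabla g\|_{L^2}D(f,f)^{1/2}=o(|\Lambda|).
\end{equation}
Since $\int f=0$, this gives $\int(1-g)\rho=o(|\Lambda|)$. On the layer we use H\"older's inequality and \eqref{eq:apriori}. Altogether,
\begin{equation}\label{eq:outer}
\int_{\RR^3\setminus\Omega'}\bigl(\rho+\rho^{4/3}\bigr)+\int_{\Omega\setminus\Omega'}|W|\rho=o(|\Lambda|).
\end{equation}

We now bound the three terms of \eqref{eq:cluster} from below. Put $\delta_\sigma=\rho_\sigma-\rho_P$. For the kinetic energy, the IMS localization formula and \eqref{eq:outer} give
\begin{equation}\label{eq:l1}
T(\gamma)\ge\sum_\sigma T(\chi\gamma_\sigma\chi)-o(|\Lambda|).
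\end{equation}
For the Coulomb energy, we use $\frac12D(f,f)\ge\int\zeta f-\frac1{8\pi}\int|\nabla\zeta|^2$ with $\zeta=g\phi$. On $\Omega$ we have $f=f^*+(\rho-\rho^*)$. So \eqref{eq:CL}, \eqref{eq:Cper} and \eqref{eq:outer} give
\begin{equation}\label{eq:l2}
C_\Lambda(\rho)\ge|\Lambda|C^*+\int g(\phi+W)(\rho-\rho^*)-o(|\Lambda|).
\end{equation}
For the exchange-correlation energy, \eqref{eq:outer} gives
\begin{equation}\label{eq:l3}
\int F(\rho_+,\rho_-)=|\Lambda|\int_\Gamma F(\rho_P,\rho_P)+\int gv(\rho-\rho^*)+\int_{\Omega'}R(\delta)+o(|\Lambda|).
\end{equation}
By \eqref{eq:gf}, we also have $\int g(\rho-\rho^*)=o(|\Lambda|)$, so additive constants in the potential are harmless. Adding \eqref{eq:l1}--\eqref{eq:l3} and using \eqref{eq:Vstar}, we get
\begin{equation}\label{eq:sum}
\cE_\Lambda(\gamma)\ge|\Lambda|I_\per+J_++J_-+\alpha\int_{\Omega'}R(\delta)-o(|\Lambda|),
\end{equation}
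where
\[
J_\sigma=T(\chi\gamma_\sigma\chi)-|\Lambda|\,\underline T(P)+\int g(V-\mu)\delta_\sigma .
\]

To estimate $J_\sigma$, we insert the cluster into the infinite crystal. Choose $N$ so large that the translates of $\overline\Omega$ by $N\cL$ are disjoint. Let $\tilde g$ be the sum of the corresponding translates of $g$, and put $\tilde\eta=\sqrt{1-\tilde g}$. Let $\tilde\gamma_\sigma$ be $\tilde\eta P\tilde\eta$ plus the sum of the translates of $\chi\gamma_\sigma\chi$ by $N\cL$. This operator is $N\cL$-periodic and lies between $0$ and $1$.

The kinetic energy density of $\tilde\eta P\tilde\eta$ vanishes on $\Omega'$, and equals that of $P$ away from the translates of $\Omega$. Its integral over the layer is $o(|\Lambda|)$, uniformly in $N$. Moreover, the density of $\tilde\gamma_\sigma-P$ equals $g\delta_\sigma$ on $\Omega$ and vanishes away from the translates of $\Omega$. Therefore
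\[
J_\sigma=N^3\cK(\tilde\gamma_\sigma)+o(|\Lambda|).
\]
On $\Omega'\times\Omega'$ the kernel of $\tilde\gamma_\sigma$ is that of $\gamma_\sigma$. For $x\in\Omega'$, it follows that
\[
\rho_{(\tilde\gamma_\sigma-P)^2}(x)\ge h_\sigma(x):=\int_{\Omega'}|\gamma_\sigma(x,y)-P(x,y)|^2\ud y .
\]
Proposition~\ref{prop:LT}, whose constant does not depend on $N$, now gives
\[
J_\sigma\ge c_1\int_{\Omega'}\bigl(\Phi(\delta_\sigma)+\Phi(h_\sigma)\bigr)-o(|\Lambda|).
\]
Combining this with \eqref{eq:sum} and \eqref{eq:R}, we arrive at
\begin{equation}\label{eq:lower}
\cE_\Lambda(\gamma)\ge|\Lambda|I_\per+\frac{c_1}2\sum_\sigma\int_{\Omega'}\bigl(\Phi(\delta_\sigma)+\Phi(h_\sigma)\bigr)-o(|\Lambda|).
\end{equation}
Together with \eqref{eq:upper}, this proves that $E_\Lambda/|\Lambda|\to I_\per$.

For states as in (c), the integrals in \eqref{eq:lower} are $o(|\Lambda|)$. Since $|t|\le s+\Phi(t)/s$ for $0<s\le1$, we obtain $\int_{\Omega'}(|\delta_\sigma|+h_\sigma)=o(|\Lambda|)$. The contributions from outside $\Omega'$ are $o(|\Lambda|)$ by \eqref{eq:outer}, because $\int|\gamma_\sigma(x,y)|^2\ud y\le\rho_\sigma(x)$, and likewise for $P$. This proves (c).

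\subsection{Integer occupation numbers}

It remains to prove \eqref{eq:upper} with projectors, since the lower bound already applies to them. We round the occupation numbers at random, in the spirit of Lieb's variational principle \cite{Lieb}, using the pivotal rule of \cite{DT}.

For the state \eqref{eq:trial} we have $\Tr\gamma_\sigma=Z|\Lambda|/2$, and
\[
\Tr\gamma_\sigma^2\ge\iint_{\Omega'\times\Omega'}|P(x,y)|^2\ud x\ud y=Z|\Lambda|/2-o(|\Lambda|).
\]
By approximation we may assume that $\gamma_\pm$ have finite rank, with the same total trace. List the eigenvalues $n_i$ and eigenfunctions $u_i$ of both spins together. Then
\[
\kappa:=\sum_in_i(1-n_i)=o(|\Lambda|).
\]

As long as two occupation numbers $n_i,n_j$ are fractional, replace them by $n_i+t$ and $n_j-t$. Here $t$ is a centered random variable whose two values are the endpoints of the admissible interval. Each step makes one more occupation number integral. The total is an integer, so the process ends with a random pair $\gamma'$ of projectors. Its occupation numbers $n_i'$ have mean $n_i$ and variance $n_i(1-n_i)$.

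The terms of the energy that are linear in $\gamma$ keep their expectation. Put $D_i=D(|u_i|^2,|u_i|^2)$, so that $D_i\le C\|\nabla u_i\|_{L^2}$ by Hardy's inequality. One step raises the expected Hartree energy by at most $\frac12\mathbb E[t^2](D_i+D_j)$. Summing over the steps, the total increase is at most
\[
\frac12\sum_in_i(1-n_i)D_i\le C\kappa^{1/2}T(\gamma)^{1/2}=o(|\Lambda|).
\]
Finally, $\sum_\sigma\mathbb E\|\rho'_\sigma-\rho_\sigma\|_{L^1}\le2\kappa$, and $\mathbb E\int(\rho+\rho')^{5/3}\le CT(\gamma)$ by the Lieb--Thirring inequality. By \eqref{eq:F} and the Cauchy--Schwarz inequality, the expected change in the exchange-correlation energy is also at most $C\kappa^{1/2}T(\gamma)^{1/2}$.

Some realization of $\gamma'$ therefore has energy at most $|\Lambda|I_\per+o(|\Lambda|)$. This proves (b), and completes the proofs of Theorems~\ref{thm3}, \ref{thm1} and~\ref{thm2}.\qed

\section{Discussion and future works}\label{sec:discussion}

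Some restriction on the strength of exchange is to be expected, in view of the symmetry breaking proved in \cite{GLN}. Theorem~\ref{thm1} shows that compression alone makes the physical exchange term weak enough. The locality of the functional matters here. With the nonlocal Hartree--Fock exchange, the uniform electron gas is unstable at every density \cite{Ov,GHL}.

The thresholds $a_0$ and $\alpha_0$ come from a compactness argument and are not explicit. In particular, we make no claim about any given material at ambient pressure. A quantitative form of Lemma~\ref{lem:response} would be the first step in that direction.

Theorem~\ref{thm1} leaves out a null set of resonant lattices, for which a van Hove singularity may approach the Fermi level. Theorem~\ref{thm2} assumes (R1) and (R2) for metals, and we do not know whether (R2) holds automatically for periodic Schr\"odinger operators in three dimensions. Finally, gradient corrections would require a version of \eqref{eq:LT} that also controls $\nabla\rho_Q$.

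\begin{thebibliography}{99}

\bibitem{CDL} E.~Canc\`es, A.~Deleurence and M.~Lewin. A new approach to the modeling of local defects in crystals: the reduced Hartree--Fock case. \emph{Comm. Math. Phys.}, 281:129--177, 2008.

\bibitem{CCW} A.~Carbery, M.~Christ and J.~Wright. Multidimensional van der Corput and sublevel set estimates. \emph{J. Amer. Math. Soc.}, 12:981--1015, 1999.

\bibitem{CLL98} I.~Catto, C.~Le Bris and P.-L.~Lions. \emph{The Mathematical Theory of Thermodynamic Limits: Thomas--Fermi Type Models}. Oxford University Press, 1998.

\bibitem{CLL01} I.~Catto, C.~Le Bris and P.-L.~Lions. On the thermodynamic limit for Hartree--Fock type models. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 18:687--760, 2001.

\bibitem{DT} J.-C.~Deville and Y.~Till\'e. Unequal probability sampling without replacement through a splitting method. \emph{Biometrika}, 85:89--101, 1998.

\bibitem{ELu} W.~E and J.~Lu. The Kohn--Sham equation for deformed crystals. \emph{Mem. Amer. Math. Soc.}, 221(1040), 2013.

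\bibitem{Fef} C.~Fefferman. The thermodynamic limit for a crystal. \emph{Comm. Math. Phys.}, 98:289--311, 1985.

\bibitem{FLLS} R.~L.~Frank, M.~Lewin, E.~H.~Lieb and R.~Seiringer. A positive density analogue of the Lieb--Thirring inequality. \emph{Duke Math. J.}, 162:435--495, 2013.

\bibitem{GHL} D.~Gontier, C.~Hainzl and M.~Lewin. Lower bound on the Hartree--Fock energy of the electron gas. \emph{Phys. Rev. A}, 99:052501, 2019.

\bibitem{GL} D.~Gontier and S.~Lahbabi. Convergence rates of supercell calculations in the reduced Hartree--Fock model. \emph{ESAIM Math. Model. Numer. Anal.}, 50:1403--1424, 2016.

\bibitem{GLN} D.~Gontier, M.~Lewin and F.~Q.~Nazar. The nonlinear Schr\"odinger equation for orthonormal functions: existence of ground states. \emph{Arch. Ration. Mech. Anal.}, 240:1203--1254, 2021.

\bibitem{GLO} D.~Gontier, J.~Lu and C.~Ortner. Thermodynamic limits of electronic systems. arXiv:2309.05118, 2023.

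\bibitem{HLS} C.~Hainzl, M.~Lewin and J.~P.~Solovej. The thermodynamic limit of quantum Coulomb systems. Part II. Applications. \emph{Adv. Math.}, 221:488--546, 2009.

\bibitem{HHLMSW} M.~Holst, H.~Hu, J.~Lu, J.~L.~Marzuola, D.~Song and J.~Weare. Symmetry breaking and the generation of spin ordered magnetic states in density functional theory due to Dirac exchange for a hydrogen molecule. arXiv:1902.03497.

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1995.

\bibitem{Lieb} E.~H.~Lieb. Variational principle for many-fermion systems. \emph{Phys. Rev. Lett.}, 46:457--459, 1981.

\bibitem{LS} E.~H.~Lieb and B.~Simon. The Thomas--Fermi theory of atoms, molecules and solids. \emph{Adv. Math.}, 23:22--116, 1977.

\bibitem{LT} E.~H.~Lieb and W.~E.~Thirring. Bound for the kinetic energy of fermions which proves the stability of matter. \emph{Phys. Rev. Lett.}, 35:687--689, 1975.

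\bibitem{Ov} A.~W.~Overhauser. Spin density waves in an electron gas. \emph{Phys. Rev.}, 128:1437--1452, 1962.

\bibitem{Ric} J.~Ricaud. Symmetry breaking in the periodic Thomas--Fermi--Dirac--von Weizs\"acker model. \emph{Ann. Henri Poincar\'e}, 19:3129--3177, 2018.

\bibitem{Rum} M.~Rumin. Balanced distribution-energy inequalities and related entropy bounds. \emph{Duke Math. J.}, 160:567--597, 2011.

\end{thebibliography}

\end{document}
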